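\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\hd}[1]{\smallskip\noindent\textbf{#1}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\begin{document}

\title[Sharp spectral asymptotics for homogenization]{Sharp spectral asymptotics for homogenization of the elliptic Dirichlet problem in an arbitrary bounded open set}
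\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Periodic differential operators, homogenization, Weyl's formula, integrated density of states, Toeplitz matrices}
\subjclass[2020]{Primary 35B27, 35P20; Secondary 47B35}

\begin{abstract}
Let $\OO\subset\R^d$ be any bounded open set, and let $\A_{D,\e}$ be the matrix elliptic operator $b(\D)^*g(x/\e)b(\D)$ in $\OO$ with the Dirichlet condition. The periodic matrix $g$ is bounded, positive definite and merely measurable. We prove that the number of eigenvalues of $\A_{D,\e}$ below $\lambda$ equals $|\OO|\e^{-d}\NN(\e^2\lambda)$, where $\NN$ is the integrated density of states, with an error of at most $C\lambda^{d/2}$ times the volume of the boundary layer of width $\lambda^{-1/2}$. The constant is independent of $\OO$, $\e$ and $\lambda$, provided that $\e^2\lambda$ stays bounded and away from a discrete set of positive critical energies. In a Lipschitz domain the error has the sharp order $\lambda^{(d-1)/2}$. In particular, the logarithm in Courant's remainder estimate for the Laplacian can be removed in every Lipschitz domain.
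\end{abstract}

\maketitle

\section*{Introduction}

We study the spectrum of a periodic differential operator (DO) with a small period in a bounded domain. General references on homogenization are the monographs [BeLP], [BaPa], [ZhKO].

\hd{0.1. Operator error estimates and the Dirichlet spectrum.}
Let $\A_\e=b(\D)^*g(x/\e)b(\D)$, where $b(\D)$ is a first order matrix DO and $g$ is a bounded, positive definite, periodic matrix. Birman and Suslina [BSu] proved that the resolvent of $\A_\e$ in $L_2(\R^d;\C^n)$ differs in norm by $O(\e)$ from the resolvent of an effective operator $\A^0$ with constant coefficients. For the Dirichlet realization $\A_{D,\e}$ in a domain $\OO$ of class $C^2$, Pakhnin and Suslina [PSu] approximated $\A_{D,\e}^{-1}$ in the $(L_2\to H^1)$-norm with error $O(\e^{1/2})$; the loss comes from the boundary layer. Suslina [Su] then showed that
$$
\|\A_{D,\e}^{-1}-(\A^0_D)^{-1}\|_{L_2(\OO)\to L_2(\OO)}\le C\e .
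$$

For the eigenvalues this gives $|\lambda_{j,\e}-\lambda_j^0|\le C\e j^{4/d}$. Under additional regularity assumptions, Kenig, Lin and Shen [KLS] improved the bound to
$$
|\lambda_{j,\e}-\lambda_j^0|\le C\e j^{3/d}.
\eqno(0.1)
$$
First order corrections for fixed $j$ were found in [Pr], [Z]. Since both eigenvalues are of order $j^{2/d}$, these results give no information for $j\asymp\e^{-d}$, that is, at energies of order $\e^{-2}$. There the Bloch bands of $\A_1$ take over. The limit of the rescaled spectrum was described by Allaire and Conca [AC] (see [CDG] for quasiperiodic operators), and the leading term of the number of eigenvalues is given by the integrated density of states $\NN$, see [Sh].

Our aim is a single formula for the eigenvalue counting function $N(\lambda;\A_{D,\e})$ which covers both ranges of energies and has a remainder of sharp order.

\hd{0.2. The remainder in Weyl's formula.}
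This problem is nontrivial even if the coefficients do not oscillate. For the Dirichlet Laplacian, Courant [C] proved in 1920 that
$$
N(\lambda;-\Delta_D)=(2\pi)^{-d}v_d|\OO|\lambda^{d/2}+O(\lambda^{(d-1)/2}\log\lambda),
\eqno(0.2)
$$
where $v_d$ is the volume of the unit ball. For smooth boundaries the logarithm was removed by Seeley [Se] and Pham The Lai [Ph]. Ivrii found the second term under a condition on periodic billiard trajectories [I1], and later reduced the required smoothness of the boundary to a little more than $C^1$ [I3]. All these results rest on the propagation of waves near the boundary.

For rough boundaries, the estimates are expressed in terms of the layer
$$
B_r=B_r(\OO)=\{x\in\OO:\ \dist(x,\partial\OO)<r\}.
$$
Netrusov and Safarov [NS] bounded the remainder by $C\lambda^{(d-1)/2}\int_0^{\sqrt\lambda}|B_{1/t}|\,dt$; see also [L]. If $|B_r|=O(r)$, as in a Lipschitz domain, this is again (0.2). Frank and Larson [FL] obtained two-term asymptotics in Lipschitz domains for Riesz means of every positive order. To our knowledge, the logarithm has not been removed for the counting function itself in such domains.

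\hd{0.3. Main results.}
The main result is Theorem 5.1. It states that, for \textit{every} bounded open set $\OO$,
$$
\bigl|N(\lambda;\A_{D,\e})-|\OO|\,\e^{-d}\NN(\e^2\lambda)\bigr|\le C\lambda^{d/2}\,|B_{1/\sqrt\lambda}|,
\eqno(0.3)
$$
with $C$ independent of $\OO$, $\e$ and $\lambda$. The estimate holds for $0<\e^2\lambda\le\delta$; here $\delta$ and $C$ depend only on the dimensions, the ellipticity constants and the lattice. It also holds when $\e^2\lambda$ ranges over a compact set of noncritical energies, and the critical energies form a discrete set. No smoothness of $g$ is assumed.

For constant coefficients, (0.3) is valid for all $\lambda>0$. In particular,
$$
\bigl|N(\lambda;-\Delta_D)-(2\pi)^{-d}v_d|\OO|\lambda^{d/2}\bigr|\le C(d)\,\lambda^{d/2}|B_{1/\sqrt\lambda}|,
\eqno(0.4)
$$
so that the logarithm in (0.2) is superfluous whenever $|B_r|=O(r)$.

In a Lipschitz domain the right-hand side of (0.3) is $O(\lambda^{(d-1)/2})$. It follows that the effective operator gives the counting function with this accuracy for $\lambda\le\e^{-4/3}$, and that
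$$
|\lambda_{j,\e}-\lambda_j^0|\le C(j^{1/d}+\e^2j^{4/d})
$$
(Corollary 5.3). This improves (0.1) for $\e^{-d/2}\ll j\ll\e^{-d}$. The same remainder is obtained for the Neumann problem (Theorem 5.4).

\hd{0.4. The method} uses neither wave propagation nor Tauberian theorems. The Birman--Schwinger principle reduces the problem to counting the negative eigenvalues of a Toeplitz matrix $T(a)$ on a finite set $X\subset\Z^d$. We count them with error $O(\#\partial X)$ for an arbitrary $X$ (Theorem 3.1).

Such an error is easy to obtain \textit{on average} over a monotone family of symbols. The new point is that the averaging can be made free of cost. A translation of the symbol $a(k)$ does not change the spectrum of $T(a)$, whatever the set $X$, and near any given point of the Fermi surface $\{\det a=0\}$ a suitable translation is monotone. No translation is monotone on the whole surface. We therefore prove that, up to $O(\#\partial X)$, the effect of a local change of the symbol on the count depends only on the symbol near the place of that change.

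Several tools are borrowed. Averaging over a monotone family goes back to Birman and Solomyak [BSo], and we carry it out with almost analytic extensions as in [HSj]. Our condition on the symbol is a form of Ivrii's microhyperbolicity [I2]. The discreteness of the set of critical energies is in essence due to Gérard and Nier [GN]. The rotation in Lemma 3.4 is a standard device of $K$-theory. The uniformity of (0.3) as $\e^2\lambda\to0$ comes from the operator error estimate of [BSu].

\hd{0.5. Questions left open.}
For nonconstant $g$ we claim nothing when $\e^2\lambda$ tends to infinity or to a positive critical energy. We do not obtain a second term of the asymptotics.

\hd{0.6. The plan of the paper.}
Section 1 describes the periodic operator and its density of states. Section 2 contains auxiliary statements on Toeplitz matrices, and Section 3 the estimate for their negative index. In Section 4 the boundary value problem is reduced to a Toeplitz matrix. The main results are stated and proved in Section 5.

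\hd{0.7. Notation.}
We put $\D=-i\nabla$. For a selfadjoint operator $H$, $N(\lambda;H)$ is the number of eigenvalues less than $\lambda$, counted with multiplicity, and $\ind H=N(0;H)$. For a Hermitian form, $\ind$ is the largest dimension of a subspace on which the form is negative definite. The trace norm is $\|\cdot\|_1$. For a matrix $H$ we write $\im H=(H-H^*)/2i$. The measure of a set in $\R^d$ is $|\cdot|$, and $\#$ denotes cardinality. Norms without a subscript are $L_2$-norms, $\ell_2$-norms or the corresponding operator norms. The constants $C$, $c>0$ may change from line to line.

\section*{\S 1. The periodic operator in $L_2(\R^d;\C^n)$}

\hd{1.1. The class of operators.}
Let $\Gamma\subset\R^d$ be a lattice with cell $\Omega$, and let $\widetilde\Omega$ be the central Brillouin zone of the dual lattice. Let $g$ be a measurable $\Gamma$-periodic Hermitian $(m\times m)$-matrix with $g>0$ and $g,g^{-1}\in L_\infty$. Let $b(\D)=\sum_{l=1}^d b_lD_l$, where the $b_l$ are constant $(m\times n)$-matrices such that
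$$
\alpha_0|\xi|^2\le b(\xi)^*b(\xi)\le\alpha_1|\xi|^2,\qquad \xi\in\R^d,\quad \alpha_0>0.
$$
We call $d$, $m$, $n$, $\alpha_0$, $\alpha_1$, $\|g\|_{L_\infty}$, $\|g^{-1}\|_{L_\infty}$, $\Gamma$ the \textit{problem data}. The operator $\A_\e$ corresponds to the form
$$
\fa_\e[u]=\int\langle g(x/\e)b(\D)u,b(\D)u\rangle\,dx,\qquad u\in H^1(\R^d;\C^n).
$$
By the Fourier transformation,
$$
c_0\|\nabla u\|^2\le\fa_\e[u]\le c_1\|\nabla u\|^2,\qquad c_0=\alpha_0\|g^{-1}\|_{L_\infty}^{-1},\quad c_1=\alpha_1\|g\|_{L_\infty}.
\eqno(1.1)
$$
We write $\A=\A_1$, $\fa=\fa_1$. For a bounded open set $\OO$, the restriction of $\fa_\e$ to $H^1_0(\OO;\C^n)$ defines the operator $\A_{D,\e}$, which has discrete spectrum.

\hd{1.2. The effective operator.}
Let $\Lambda$ be a periodic solution of $b(\D)^*g(b(\D)\Lambda+1)=0$, and let $g^0$ be the mean value of $g(b(\D)\Lambda+1)$. Then $g^0>0$, $|g^0|\le\|g\|_{L_\infty}$ and $|(g^0)^{-1}|\le\|g^{-1}\|_{L_\infty}$. The effective operator is $\A^0=S(\D)$, where $S(\xi)=b(\xi)^*g^0b(\xi)$. Its Dirichlet realization is denoted by $\A_D^0$. We use the following result [BSu, Chapter 4, Theorem 2.1].

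\hd{Theorem 1.1.} \textit{For $0<\e\le1$ we have $\|(\A_\e+I)^{-1}-(\A^0+I)^{-1}\|\le C\e$, where $C$ depends only on the problem data.}

\hd{1.3. The density of states and the critical energies.}
The Gelfand transformation decomposes $\A$ into the operators $\A(k)$ in $L_2(\Omega;\C^n)$, given on periodic $H^1$-functions by the forms
$$
\fa(k)[u]=\int_\Omega\langle g\,b(\D+k)u,b(\D+k)u\rangle\,dx.
$$
The \textit{integrated density of states} is
$$
\NN(\mu)=(2\pi)^{-d}\int_{\widetilde\Omega}N(\mu;\A(k))\,dk .
$$
It does not change if $\Gamma$ is replaced by a sublattice. The same quantity for $\A_\e$ equals $\e^{-d}\NN(\e^2\lambda)$. For $\A^0$ it equals $\nu_0\lambda^{d/2}$, where $\nu_0=(2\pi)^{-d}\int_{\R^d}N(1;S(\xi))\,d\xi$.

\hd{Definition 1.2.} A number $\mu\ge0$ is \textit{noncritical} if for every $k$ there is a vector $e\in\R^d$ such that
$$
\partial_e\fa(k)[u]>0\quad\text{for all }\ 0\ne u\in\Ker(\A(k)-\mu).
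$$
Here $\partial_e$ is the derivative in $k$ in the direction $e$. The set of all other $\mu\ge0$ is denoted by $\mathcal T$.

\smallskip
At a simple eigenvalue the condition says that the group velocity is nonzero. Band crossings are allowed, and the points of spectral gaps are noncritical. We shall see in Proposition 4.3 that $\mathcal T$ has no finite accumulation points.

\hd{1.4. The density of states near zero.} The next statement is needed only for Corollary 5.3.

\hd{Proposition 1.3.} \textit{For small $\mu>0$ we have $\NN(\mu)=\mu^{d/2}\nu(\mu)$, where $\nu$ is analytic near zero and $\nu(0)=\nu_0$.}

\hd{Proof.}
We recall some facts from [BSu, Chapters 1--3]. We have $\A(k)\ge c_0|k|^2$ for $k\in\widetilde\Omega$. For small $k$, the first $n$ eigenvalues of $\A(k)$ are those of an analytic Hermitian matrix $E(k)=S(k)+O(|k|^3)$, and the other eigenvalues stay away from zero.

Put $\mu=\tau^2$ and $Z(\tau,r,\vartheta)=\tau^{-2}E(\tau r\vartheta)$, $|\vartheta|=1$. This matrix is analytic also at $\tau=0$, where it equals $r^2S(\vartheta)$. Let $r_-=c_1^{-1/2}/2$ and $r_+=2c_0^{-1/2}$. For small real $\tau$ we have $Z<1$ for $r\le r_-$, $Z>1$ at $r_+$, and $\partial_rZ>0$ on $[r_-,r_+]$. Hence the eigenvalues of $Z$ cross the level $1$ at $n$ points $r_1,\dots,r_n$, and
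$$
\tau^{-d}\NN(\tau^2)=\frac{1}{d\,(2\pi)^d}\int_{|\vartheta|=1}\sum_{l=1}^n r_l(\tau,\vartheta)^d\,d\vartheta,\qquad\tau>0 .
$$
By Rouch\'e's theorem, the $r_l$ are all the zeros of $\det(Z-1)$ inside a fixed contour which surrounds $[r_-,r_+]$ in the right half-plane. By the residue theorem the integral is analytic in $\tau$. It is even, since $Z(-\tau,r,-\vartheta)=Z(\tau,r,\vartheta)$, and at $\tau=0$ the right-hand side equals $\nu_0$. $\bullet$

\section*{\S 2. Auxiliary statements on Toeplitz matrices}

\hd{2.1. Products.}
Let $\T^d=\R^d/2\pi\Z^d$, and let $\MM$ be the mean value over $\T^d$. A \textit{symbol} is a $C^\infty$-function $f(k)=\sum_{y\in\Z^d}\widehat f(y)e^{-i\langle k,y\rangle}$ whose values are $(p\times p)$-matrices. Convolution with $\widehat f$ in $\ell_2(\Z^d;\C^p)$ is denoted by $\Op(f)$.

Let $X\subset\Z^d$ be a finite set and $P$ the projection onto $\ell_2(X;\C^p)$. We put $T(f)=P\Op(f)P$, viewed as a matrix in this subspace. Clearly,
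$$
\Tr T(f)=\#X\cdot\MM(\tr f),\qquad
T(f(\cdot+\xi))=e^{-i\langle\xi,x\rangle}\,T(f)\,e^{i\langle\xi,x\rangle},\quad\xi\in\R^d.
\eqno(2.1)
$$
With $|y|_1=\sum|y_l|$, define
$$
\rho(x)=\min_{y\notin X}|x-y|_1,\qquad \partial X=\{x:\rho(x)=1\},\qquad w(x)=\rho(x)^{-(d+1)/2}\quad(x\in X).
$$
We also write $w$ for the corresponding diagonal matrix. Put $\ell=2d+1$. \textit{No constant in Sections 2 and 3 depends on $X$.}

\hd{Lemma 2.1.} \textit{For all symbols $f$, $h$ we have}
$$
\|w^{\pm1}T(f)w^{\mp1}\|\le C\|f\|_{C^\ell},
\eqno(2.2)
$$
$$
\|w^{-1}(T(fh)-T(f)T(h))w^{-1}\|\le C\|f\|_{C^\ell}\|h\|_{C^\ell},
\eqno(2.3)
$$
$$
\|w^2\|_1\le C\,\#\partial X,\qquad \|T(fh)-T(f)T(h)\|_1\le C\|f\|_{C^\ell}\|h\|_{C^\ell}\,\#\partial X .
\eqno(2.4)
$$

\hd{Proof.}
The operator $\Op(f)$ is the sum of the shifts by $y$ with coefficients $\widehat f(y)$, and $\sum_y|\widehat f(y)|(1+|y|_1)^{(d+1)/2}\le C\|f\|_{C^\ell}$. Since $\rho(x)\le(1+|x-x'|_1)\rho(x')$ for $x,x'\in X$, we obtain (2.2).

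If $x\in X$ and $x+y\notin X$, then $\rho(x)\le|y|_1$. Hence $\|(I-P)\Op(h)Pw^{-1}\|\le C\|h\|_{C^\ell}$. The same bound holds for $f^*$. As $T(fh)-T(f)T(h)=P\Op(f)(I-P)\Op(h)P$, this gives (2.3).

For each $x\in X$ there is $y\in\partial X$ with $\rho(x)=1+|x-y|_1$. Thus $w(x)^2\le\sum_{y\in\partial X}(1+|x-y|_1)^{-d-1}$, which proves the first inequality in (2.4). The second follows from the first and (2.3). $\bullet$

\hd{2.2. Averaging over a monotone family.}
For a Hermitian symbol $a$ and a Hermitian matrix $K$ in $\ell_2(X;\C^p)$, put
$$
R(a;K)=\ind(T(a)+K)-\#X\cdot\MM(\ind a),\qquad R(a)=R(a;0).
$$

\hd{Lemma 2.2.} \textit{Let $c_\theta$, $|\theta|\le\theta_0$, be Hermitian symbols, smooth in $(\theta,k)$, with $\partial_\theta c_\theta\ge\gamma>0$. Let $\psi\in C_0^\infty(-\theta_0,\theta_0)$ be real. Then}
$$
\Bigl|\int R(c_\theta;K)\psi(\theta)\,d\theta\Bigr|\le C\bigl(\#\partial X+\|K\|_1\bigr).
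$$
\textit{The constant depends only on $d$, $p$, $\gamma$, $\psi$ and bounds for finitely many derivatives of $c$.}

\hd{Proof.}
Put $q=\ell+2$ and $\mathcal E=\#\partial X+\|K\|_1$. If $\im H>0$, the eigenvalues of $H$ lie in the upper half-plane. Then $\Tr\log H$ is defined by the principal branch, and its differential is $\Tr(H^{-1}dH)$. For a symbol $f$ with $\im f>0$, let
$$
\Phi(f,K)=\Tr\log(T(f)+K)-\#X\cdot\MM(\tr\log f).
$$
By (2.1), the derivative of $\Phi$ in a direction $(\dot f,\dot K)$ equals
$$
\dot\Phi=\Tr\Bigl[\bigl(T(\dot f)-T(\dot ff^{-1})T(f)+\dot K-T(\dot ff^{-1})K\bigr)(T(f)+K)^{-1}\Bigr].
$$
Suppose that $\im f\ge c\sigma$, $0<\sigma\le1$, and $\|f\|_{C^\ell}\le C$. Then $\|(T(f)+K)^{-1}\|\le C\sigma^{-1}$ and $\|f^{-1}\|_{C^\ell}\le C\sigma^{-\ell-1}$. So (2.4) gives
$$
|\dot\Phi|\le C\sigma^{-q}\bigl(\|\dot f\|_{C^\ell}\,\mathcal E+\|\dot K\|_1\bigr).
\eqno(2.5)
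$$
Since $\Phi(i,0)=0$, integration along the segment from $(i,0)$ to $(f,K)$ yields
$$
|\Phi(f,K)|\le C\sigma^{-q}\mathcal E.
\eqno(2.6)
$$

Now let
$$
\widetilde c(\theta,\sigma)=\sum_{s=0}^q\frac{(i\sigma)^s}{s!}\,\partial_\theta^sc_\theta,
$$
and define $\widetilde\psi$ from $\psi$ in the same way. With $\bar\partial=\partial_\sigma-i\partial_\theta$ we have $\|\bar\partial\widetilde c\|_{C^\ell}+|\bar\partial\widetilde\psi|\le C\sigma^q$. Moreover, $\im\widetilde c\ge\gamma\sigma/2$ for $0<\sigma\le\sigma_0$, if $\sigma_0$ is small. Put
$$
I(\sigma)=\int\Phi(\widetilde c,K)\,\widetilde\psi\,d\theta .
$$
Then $I'(\sigma)=\int\bar\partial\bigl(\Phi(\widetilde c,K)\widetilde\psi\bigr)\,d\theta$. By (2.5) and (2.6), $|I'(\sigma)|\le C\mathcal E$ and $|I(\sigma_0)|\le C\mathcal E$. Hence $|I(\sigma)|\le C\mathcal E$ for $0<\sigma\le\sigma_0$.

Finally, fix $X$ and $K$ and let $\sigma\to0$. We have $\Phi(\widetilde c,K)=O(|\log\sigma|)$ and $\widetilde\psi-\psi=O(\sigma)$, while $\im\Phi$ is bounded. By strict monotonicity, $T(c_\theta)+K$ is invertible for all but finitely many $\theta$, and so is $c_\theta(k)$ for each $k$. At such points the arguments of the eigenvalues tend to $\pi$ or $0$ according to the sign of the limit. By dominated convergence, $\im I(\sigma)\to\pi\int R(c_\theta;K)\psi\,d\theta$. $\bullet$

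\section*{\S 3. The negative index of a Toeplitz matrix}

\hd{3.1. The result.}
We call a Hermitian symbol $a$ \textit{regular} if for every $k$ there is $e\in\R^d$ such that the matrix $\partial_ea(k)$ is positive definite on $\Ker a(k)$. Compactness of sets of symbols refers to the topology of $C^\infty$.

\hd{Theorem 3.1.} \textit{Let $\fK$ be a compact set of regular symbols. There is a constant $C$ such that, for all $a\in\fK$ and all finite $X\subset\Z^d$,}
$$
\bigl|\ind T(a)-\#X\cdot\MM(\ind a)\bigr|\le C\,\#\partial X .
$$

In this section we write $\alpha\approx\alpha'$ if $|\alpha-\alpha'|\le C\,\#\partial X$. The constant is uniform as long as the regular symbols involved stay in a compact set of regular symbols. The theorem says that $R(a)\approx0$.

\hd{3.2. Local models.}
Fix a regular symbol $a_*$. If $\partial_ea_*(k)$ is positive definite on $\Ker a_*(k)$, then $\partial_ea_*(k)+\beta a_*(k)^2>0$ for large $\beta$, and conversely. Hence there are a finite open cover $U_1,\dots,U_{j_*}$ of $\T^d$, vectors $e_j$ and a number $\beta>0$ such that
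$$
\partial_{e_j}a_*+\beta a_*^2>0\quad\text{on }\overline{U_j}.
\eqno(3.1)
$$
This also shows that the regular symbols form an open set in the $C^1$-norm.

Choose smooth functions $\chi_j,\varphi_j,\omega_j:\T^d\to[0,1]$ such that
$$
\sum_j\chi_j=1,\qquad\varphi_j=1\text{ near }\supp\chi_j,\qquad\omega_j=1\text{ on }\supp\varphi_j,\qquad\supp\omega_j\subset U_j.
$$
For a Hermitian symbol $a$ and $\theta\in\R$ put
$$
a_{j,\theta}(k)=(a+\beta\theta a^2)(k+\theta e_j),\qquad
a^\sharp_{j,\theta}=\omega_j\,a_{j,\theta}+(1-\omega_j)(a_*+\theta).
$$
For $a=a_*$ and $\theta=0$, both symbols equal $a_*$, and
$$
\partial_\theta a^\sharp_{j,\theta}=\omega_j(\partial_{e_j}a_*+\beta a_*^2)+1-\omega_j>0
$$
on the whole torus, by (3.1). By continuity, there are $\eta,\theta_0,\gamma>0$ such that the following holds for $\|a-a_*\|_{C^1}\le2\eta$, $|\theta|\le\theta_0$ and all $j$:

(i) the symbols $a$, $a_{j,\theta}$, $a^\sharp_{j,\theta}$ are regular, and $1+\beta\theta a\ge1/2$;

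(ii) $\partial_\theta a^\sharp_{j,\theta}\ge\gamma$;

(iii) $\varphi_j(k-\theta e_j)=1$ for $k\in\supp\chi_j$.

A compact set of regular symbols is covered by finitely many balls $\|a-a_*\|_{C^1}<\eta$. So in the proofs of Lemma 3.2 and Theorem 3.1 we may assume that $a$ lies in one such ball. We fix $\psi\in C_0^\infty(-\theta_0,\theta_0)$ with $\psi\ge0$ and $\int\psi=1$.

\hd{3.3. Stability under perturbations near the boundary.}

\hd{Lemma 3.2.} \textit{Let $a$ be a regular symbol or a direct sum of two regular symbols, and let $s>0$. If $-sw^2\le K\le sw^2$, then $\ind(T(a)+K)\approx\ind T(a)$, with a constant depending also on $s$.}

\hd{Proof.}
Put $\widehat T(a)=w^{-1}T(a)w^{-1}$, and let $\mathcal L(a,s)$ be the spectral subspace of $\widehat T(a)$ for the interval $[-s,s)$. By the law of inertia,
$$
\dim\mathcal L(a,s)=\ind(T(a)-sw^2)-\ind(T(a)+sw^2).
\eqno(3.2)
$$
Both indices in the lemma lie between the two indices in (3.2). So it suffices to show that $\dim\mathcal L(a,s)\approx0$. This dimension is additive under direct sums, and we may take $a$ regular.

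For $|\theta|\le\theta_0$ let $c_{j,\theta}(k)=a^\sharp_{j,\theta}(k-\theta e_j)$. By (iii), $c_{j,\theta}\chi_j=fa$, where $f=\chi_j(1+\beta\theta a)$. Applying (2.3) to both products, we obtain
$$
\bigl\|w^{-1}\bigl(T(c_{j,\theta})T(\chi_j)-T(f)T(a)\bigr)w^{-1}\bigr\|\le C.
$$
For $v\in\ell_2(X;\C^p)$ put $v_j=wT(\chi_j)w^{-1}v$, so that $v=\sum_jv_j$. The last inequality and (2.2) give
$$
\|\widehat T(c_{j,\theta})v_j\|\le C_1\bigl(\|\widehat T(a)v\|+\|v\|\bigr),
\eqno(3.3)
$$
with $C_1$ independent of $\theta$ and $s$.

Put $s'=2j_*C_1(s+1)$. By (ii), we may apply Lemma 2.2 to the family $a^\sharp_{j,\theta}$ with $K=\pm s'w^2$. Subtracting the two results and using (3.2) and (2.4), we find
$$
\int\dim\mathcal L(a^\sharp_{j,\theta},s')\,\psi(\theta)\,d\theta\le C\,\#\partial X .
$$
By (2.1), $\widehat T(a^\sharp_{j,\theta})$ and $\widehat T(c_{j,\theta})$ are unitarily equivalent. Hence for each $j$ there is $\theta_j$ such that the subspace $\mathcal L_j=\mathcal L(c_{j,\theta_j},s')$ has dimension at most $C\,\#\partial X$.

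Suppose that $v\in\mathcal L(a,s)$ and $v_j\perp\mathcal L_j$ for all $j$. Then (3.3) gives $s'\|v_j\|\le C_1(s+1)\|v\|$. Summing over $j$, we get $\|v\|\le\|v\|/2$, so $v=0$. Therefore $\dim\mathcal L(a,s)\le\sum_j\dim\mathcal L_j\le C\,\#\partial X$. $\bullet$

\hd{3.4. Congruence and locality.}

\hd{Lemma 3.3.} \textit{Let each of $a$, $a'$ be a regular symbol or a direct sum of two regular symbols. Suppose that $a'=E^*aE$ with an invertible symbol $E$. Then $R(a')\approx R(a)$, with a constant depending also on the $C^\ell$-norms of $E$ and $E^{-1}$.}

\hd{Proof.}
By (2.2) and (2.3), $T(E)^*T(a)T(E)=T(a')+K$, where $-Cw^2\le K\le Cw^2$. Lemma 3.2 for $a'$ gives
$$
\ind T(a')\le\ind\bigl(T(E)^*T(a)T(E)\bigr)+C\,\#\partial X\le\ind T(a)+C\,\#\partial X .
$$
We can interchange $a$ and $a'$ by using $E^{-1}$. Finally, $\ind a'(k)=\ind a(k)$ for all $k$. $\bullet$

\hd{Lemma 3.4.} \textit{Fix a smooth function $\varphi:\T^d\to[0,1]$. Let $a_0$, $a_1$, $c_0'$, $c_1'$ be regular symbols such that}
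$$
a_0=a_1,\ \ c_0'=c_1'\ \ \textit{where }\varphi\ne1;\qquad a_0=c_0',\ \ a_1=c_1'\ \ \textit{where }\varphi\ne0.
$$
\textit{Then $R(a_0)-R(a_1)\approx R(c_0')-R(c_1')$.}

\hd{Proof.}
Let
$$
E=\begin{pmatrix}\cos(\pi\varphi/2)\,1_p&-\sin(\pi\varphi/2)\,1_p\\ \sin(\pi\varphi/2)\,1_p&\cos(\pi\varphi/2)\,1_p\end{pmatrix}.
$$
We claim that $E^*(a_0\oplus c_1')E=a_1\oplus c_0'$. Where $\varphi=0$, the matrix $E$ is the identity, and $a_0=a_1$, $c_1'=c_0'$. Where $\varphi=1$, conjugation by $E$ interchanges the blocks, and $c_1'=a_1$, $a_0=c_0'$. Where $0<\varphi<1$, all four symbols coincide, so the direct sum commutes with $E$. By Lemma 3.3, $R(a_0)+R(c_1')\approx R(a_1)+R(c_0')$. $\bullet$

\hd{3.5. Proof of Theorem 3.1.}
Let $a\in\fK$ and $\|a-a_*\|_{C^1}\le\eta$. Put
$$
a^{(j)}=a+t(\chi_1+\dots+\chi_j),\qquad j=0,\dots,j_*,\quad|t|\le t_0,
$$
where $t_0>0$ is so small that $\|a^{(j)}-a_*\|_{C^1}\le2\eta$. Fix $j\ge1$ and write $f=a^{(j-1)}$, $h=a^{(j)}$. By (i), the symbols used below range over a compact set of regular symbols as $a$, $t$ and $\theta$ vary.

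The symbol $f_{j,\theta}$ is a translate of $E^*fE$, where $E=(1+\beta\theta f)^{1/2}$. By (2.1) and Lemma 3.3, $R(f)\approx R(f_{j,\theta})$. In the same way $R(h)\approx R(h_{j,\theta})$.

We have $f=h$ outside $\supp\chi_j$. By (iii), $f_{j,\theta}=h_{j,\theta}$ and $f^\sharp_{j,\theta}=h^\sharp_{j,\theta}$ where $\varphi_j\ne1$. Where $\varphi_j\ne0$ we have $\omega_j=1$, so that $f_{j,\theta}=f^\sharp_{j,\theta}$ and $h_{j,\theta}=h^\sharp_{j,\theta}$. Thus Lemma 3.4 applies, and
$$
R(f)-R(h)\approx R(f^\sharp_{j,\theta})-R(h^\sharp_{j,\theta}),\qquad|\theta|\le\theta_0 .
$$
The left-hand side does not depend on $\theta$. Integrate against $\psi(\theta)$. By (ii) and Lemma 2.2, the integral of each term on the right is $O(\#\partial X)$. Hence $R(a^{(j-1)})\approx R(a^{(j)})$.

Summing over $j$, we obtain $R(a)\approx R(a+t)$ for $|t|\le t_0$. We now average over $t$ with a smooth weight and apply Lemma 2.2 to the family $a+t$. This gives $R(a)\approx0$. $\bullet$

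\section*{\S 4. Reduction of the Dirichlet problem to a Toeplitz matrix}

In this section $\Gamma=\Z^d$, $\Omega=(0,1)^d$, $\Omega_x=x+\Omega$ and $\e=1$. We fix $\mu_*>0$ and let $0\le\mu\le\mu_*$. Unless stated otherwise, the constants depend only on the problem data and $\mu_*$.

\hd{4.1. The symbol.}
Put $M=\mu_*+3c_1+1$, and choose an integer $L$ with $c_0L^2\ge2M$. Divide each cell into $L^d$ equal cubes. Let $\Pi$ be the orthogonal projection in $L_2(\R^d;\C^n)$ onto the functions which are constant on these cubes. Then $\Pi=JJ^*$, where $J:\ell_2(\Z^d;\C^p)\to L_2(\R^d;\C^n)$, $p=nL^d$, is the natural isometry acting cell by cell.

By the Poincar\'e inequality, $\|(I-\Pi)u\|\le L^{-1}\|\nabla u\|$. Together with (1.1), this gives
$$
\fb[u]:=\fa[u]-\mu\|u\|^2+M\|\Pi u\|^2\ge\frac{c_0}2\|\nabla u\|^2+(3c_1+1)\|u\|^2.
\eqno(4.1)
$$
Let $\B=\A-\mu+M\Pi$ be the corresponding operator.

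\hd{Lemma 4.1.} \textit{If $f\in L_2$ vanishes outside $\Omega_y$, then $\|\B^{-1}f\|_{H^1(\Omega_x)}\le Ce^{-c|x-y|}\|f\|$.}

\hd{Proof.}
We use the argument of Combes and Thomas [CT]. Let $\phi$ be a bounded real function with Lipschitz constant $\sigma\le1$. Its oscillation on a cell is at most $\sigma\sqrt d$, whence
$$
|\fb[e^{-\phi}v,e^{\phi}v]-\fb[v]|\le C\sigma\|v\|_{H^1}^2.
$$
For $v=e^\phi\B^{-1}f$ we have $\fb[e^{-\phi}v,e^\phi v]=(e^\phi f,v)$. If $\sigma$ is small, (4.1) implies $\|v\|_{H^1}\le C\|e^\phi f\|$. Now take $\phi(z)=\sigma\min\{|z-y|,|x-y|\}$. $\bullet$

\smallskip
The operator $I-MJ^*\B^{-1}J$ commutes with shifts. By Lemma 4.1 it equals $\Op(a)$, where $a=a(\cdot,\mu)$ is a Hermitian symbol with
$$
|\widehat a(y)|\le Ce^{-c|y|}.
\eqno(4.2)
$$
Let $J_0:\C^p\to L_2(\Omega;\C^n)$ be the restriction of $J$ to one cell. The Gelfand transformation gives
$$
a(k,\mu)=1-MJ(k)^*\B(k)^{-1}J(k),
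\eqno(4.3)
$$
where $J(k)=e^{-i\langle k,\cdot\rangle}J_0$ and $\B(k)=\A(k)-\mu+MJ(k)J(k)^*\ge1$. In particular, $a$ is analytic in $(k,\mu)$, and $\partial_\mu a=-MJ(k)^*\B(k)^{-2}J(k)<0$.

\hd{Lemma 4.2.} \textit{We have $\MM(\ind a)=\NN(\mu)$. The symbol $a$ is regular if and only if $\mu$ is noncritical.}

\hd{Proof.}
By the Birman--Schwinger principle, $\ind a(k)=N(\mu;\A(k))$. This proves the first claim.

The map $v\mapsto u=M\B(k)^{-1}J(k)v$ is a bijection of $\Ker a(k)$ onto $\Ker(\A(k)-\mu)$, with inverse $u\mapsto J(k)^*u$. Differentiating (4.3) and using $J(k)^*u=v$, we obtain
$$
\langle\partial_ea\,v,v\rangle=-2\re(u,\partial_eJ\,v)+M^{-1}\bigl(\partial_e\fa(k)[u]+2M\re(u,\partial_eJ\,v)\bigr)=M^{-1}\partial_e\fa(k)[u].
$$
This proves the second claim. $\bullet$

\hd{Proposition 4.3} (cf. [GN]). \textit{The set $\mathcal T\cap[0,\mu_*]$ is finite.}

\hd{Proof.}
Let $\mathcal Z$ be the set of $(k,\mu)\in[-\pi,\pi]^d\times[0,\mu_*]$ for which no matrix $\partial_ea(k,\mu)$ is positive definite on $\Ker a(k,\mu)$. Since $a$ is analytic, $\mathcal Z$ is definable in the o-minimal structure $\R_{\rm an}$. Its projection to the $\mu$-axis is $\mathcal T\cap[0,\mu_*]$.

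Suppose that this projection is infinite. By definable choice and cell decomposition [DM], there is a $C^1$-curve $(k(\mu),\mu)\in\mathcal Z$, defined on an interval, along which $a$ has constant rank. Every vector of the kernel then extends to a $C^1$-section $v(\mu)$ of the kernel. Differentiating $av=0$, we get $\langle\partial_ea\,v,v\rangle=-\langle\partial_\mu a\,v,v\rangle>0$ for $e=k'(\mu)$ and $v\ne0$. This contradicts the definition of $\mathcal Z$. $\bullet$

\hd{4.2. The boundary layer.}

\hd{Lemma 4.4.} \textit{For any bounded open set and any $r>0$, $s\ge1$, we have $|B_{sr}|\le C(d,s)|B_r|$.}

\hd{Proof.}
Let $z\in B_{sr}\setminus B_r$. The segment from $z$ to a nearest boundary point contains a point at distance $r/2$ from the boundary. The open ball of radius $r/2$ about this point lies in $B_r$. Hence $|B_r\cap\{y:|y-z|<(s+1)r\}|\ge cr^d$. Integrate over $z$ and use Fubini's theorem. $\bullet$

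\smallskip
Let $\DD\subset\R^d$ be a bounded open set, and let $\A_\DD$ be the Dirichlet realization of $\A$ in $\DD$. Put $X=\{x\in\Z^d:\overline{\Omega_x}\subset\DD\}$, and let $\DD_X$ be the interior of the union of the closed cells $\overline{\Omega_x}$, $x\in X$. Define
$$
h(z)=\dist(z,\R^d\setminus\DD_X),\qquad Y=\{z\in\R^d:h(z)\le2\},\qquad G=\DD\cap Y.
$$
The set $G$ contains $\DD\setminus\DD_X$ and all cells $\Omega_x$ with $x\in\partial X$, and $G\subset B_{3+\sqrt d}(\DD)$. By Lemma 4.4,
$$
\#\partial X\le|G|,\qquad0\le|\DD|-\#X\le|G|,\qquad|G|\le C|B_1(\DD)|.
\eqno(4.4)
$$

\hd{Lemma 4.5.} \textit{We have}
$$
\ind(T(a)+Cw^2)\le N(\mu;\A_\DD)\le\ind(T(a)-Cw^2)+C|G|.
$$

\hd{Proof.}
Put $\phi=\frac\pi2\min\{1,(h-1)_+\}$, $\zeta_0=\sin\phi$, $\zeta_1=\cos\phi$. The function $\zeta_0$ has compact support in $\DD_X$, and $\zeta_0=1$ outside $Y$. Let $W=3c_11_Y$.

\textit{Step} 1. For $V=0$ or $V=W$, let $n(V)$ be the index of the form $\fa[u]-\mu\|u\|^2-(Vu,u)$ on $H^1_0(\DD_X;\C^n)$. This form equals $\fb[u]-(Vu,u)-M\|J^*u\|^2$, and $\fb-V$ is coercive by (4.1). By the Birman--Schwinger principle, $n(V)$ is the index of the form $\|v\|^2-M\fq_V[v]$ on $\ell_2(X;\C^p)$, where
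$$
\fq_V[v]=\sup_{u\in H^1_0(\DD_X)}\bigl(2\re(Jv,u)-\fb[u]+(Vu,u)\bigr).
$$

Let $f=Jv$ and $u=\B^{-1}f$. Then $\|v\|^2-M(f,u)=(T(a)v,v)$. If the cell $\Omega_x$ meets $Y$, then $\rho(x)\le C$, so that $\rho(y)\le|x-y|_1+C$ for $y\in X$. For such cells Lemma 4.1 gives $\|u\|_{H^1(\Omega_x)}\le C\sum_ye^{-c|x-y|/2}w(y)|v(y)|$. By Young's inequality,
$$
\int_Y(|u|^2+|\nabla u|^2)\le C\|wv\|^2.
\eqno(4.5)
$$
Taking the trial function $\zeta_0u$, we obtain
$$
\fq_0[v]\ge(f,u)-\fb[(1-\zeta_0)u]\ge(f,u)-C\|wv\|^2.
$$
On the other hand, $(\B-W)^{-1}=\B^{-1}+\B^{-1}\bigl(W+W(\B-W)^{-1}W\bigr)\B^{-1}$. Hence, again by (4.5),
$$
\fq_W[v]\le((\B-W)^{-1}f,f)\le(f,u)+C\|wv\|^2.
$$
Therefore
$$
\ind(T(a)+Cw^2)\le n(0),\qquad n(W)\le\ind(T(a)-Cw^2).
\eqno(4.6)
$$
Since $n(0)\le N(\mu;\A_\DD)$, the lower estimate of the lemma follows.

\textit{Step} 2. As $\zeta_0^2+\zeta_1^2=1$, we have pointwise
$$
\sum_{j=0,1}|g^{1/2}b(\D)(\zeta_ju)|^2=|g^{1/2}b(\D)u|^2+\sum_{j=0,1}|g^{1/2}b(\nabla\zeta_j)u|^2.
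$$
The last sum is at most $c_1|\nabla\phi|^2|u|^2\le W|u|^2$. Consequently, for $u$ in the form domain of $\A_\DD$,
$$
\fa[u]-\mu\|u\|^2\ge\sum_{j=0,1}\bigl(\fa[\zeta_ju]-\mu\|\zeta_ju\|^2-(W\zeta_ju,\zeta_ju)\bigr).
$$
The map $u\mapsto(\zeta_0u,\zeta_1u)$ is injective. Thus $N(\mu;\A_\DD)\le n(W)+n'$, where $n'$ is the index of the form $\fa[v]-(\mu+3c_1)\|v\|^2$ on those elements of the form domain which vanish outside $G$.

\textit{Step} 3. Let $\mathcal L$ be a subspace on which the last form is negative definite. By (1.1), each $v\in\mathcal L$ has an extension $\widetilde v$ to $\R^d$, namely the extension by zero, such that
$$
\|\widetilde v\|_{H^1(\R^d)}\le C_2\|v\|_{L_2(\DD)}.
\eqno(4.7)
$$
Let $P_s$ be the projection onto the frequencies $|\xi|\le s$. Then
$$
\|v\|^2=(\widetilde v,1_Gv)\le C_2\|v\|\,\|P_s1_Gv\|+C_2s^{-1}\|v\|^2 .
$$
For $s=2C_2$ this gives $\|P_s1_Gv\|\ge\|v\|/(2C_2)$ on $\mathcal L$. The squared Hilbert--Schmidt norm of $P_s1_G$ equals $n(2\pi)^{-d}v_ds^d|G|$. Hence $\dim\mathcal L\le C|G|$, that is, $n'\le C|G|$. Together with (4.6), this proves the upper estimate. $\bullet$

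\smallskip
Combining Lemma 4.5 with Lemma 3.2, Theorem 3.1, Lemma 4.2 and (4.4), we arrive at the following statement.

\hd{Proposition 4.6.} \textit{Suppose that the symbol $a$ belongs to a compact set $\fK$ of regular symbols. Then, for every bounded open set $\DD$,}
$$
\bigl|N(\mu;\A_\DD)-|\DD|\,\NN(\mu)\bigr|\le C|B_1(\DD)|,
$$
\textit{where $C$ depends only on the problem data, $\mu_*$ and $\fK$.}

\section*{\S 5. Main results}

\hd{5.1. The Dirichlet problem.}

\hd{Theorem 5.1.} \textit{Let $g$ and $b(\D)$ be as in Subsection 1.1.}

$1^\circ$. \textit{There are constants $\delta>0$ and $C$, depending only on the problem data, such that for every bounded open set $\OO\subset\R^d$ and all $\e,\lambda>0$ with $\e^2\lambda\le\delta$,}
$$
\bigl|N(\lambda;\A_{D,\e})-|\OO|\,\e^{-d}\NN(\e^2\lambda)\bigr|\le C\lambda^{d/2}\,|B_{1/\sqrt\lambda}(\OO)|.
\eqno(5.1)
$$

$2^\circ$. \textit{The set $\mathcal T$ of critical energies has no finite accumulation points. If $\mathcal K\subset(0,\infty)\setminus\mathcal T$ is compact, then} (5.1) \textit{holds for all $\OO$ and all $\e,\lambda>0$ with $\e^2\lambda\in\mathcal K$. Here $C$ depends only on the periodic operator $\A$, the lattice and $\mathcal K$.}

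\smallskip
If $g$ is constant, then $\A_{D,\e}$ does not depend on $\e$, and $\e$ can be taken as small as we wish. This gives the following corollary, which contains (0.4).

\hd{Corollary 5.2.} \textit{For every bounded open set $\OO$ and every $\lambda>0$,}
$$
\bigl|N(\lambda;\A_D^0)-\nu_0|\OO|\lambda^{d/2}\bigr|\le C\lambda^{d/2}\,|B_{1/\sqrt\lambda}(\OO)|,
$$
\textit{where $C$ depends only on the problem data.}

\smallskip
If $|B_r|\le Cr$, the remainder in both statements is $O(\lambda^{(d-1)/2})$. This order cannot be improved: it is attained for the Laplacian in a cube.

\hd{Corollary 5.3.} \textit{Suppose that $|B_r(\OO)|\le Cr$ for all $r>0$; for instance, let $\OO$ be a bounded Lipschitz domain. Let $\nu$ be the function from Proposition 1.3. If $\e^2\lambda$ is sufficiently small, then}
$$
N(\lambda;\A_{D,\e})-N(\lambda;\A_D^0)=|\OO|\lambda^{d/2}\bigl(\nu(\e^2\lambda)-\nu(0)\bigr)+O(\lambda^{(d-1)/2}).
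\eqno(5.2)
$$
\textit{For all $j\ge1$ and $\e>0$, the eigenvalues of $\A_{D,\e}$ and $\A_D^0$ satisfy}
$$
|\lambda_{j,\e}-\lambda_j^0|\le C(j^{1/d}+\e^2j^{4/d}).
\eqno(5.3)
$$
\textit{The constants depend only on $\A$, the lattice and $\OO$.}

\hd{Proof.}
Formula (5.2) follows from (5.1), Corollary 5.2 and Proposition 1.3.

By (1.1) and comparison with the Laplacian, $\lambda_{j,\e}\asymp\lambda_j^0\asymp j^{2/d}$. So (5.3) is obvious unless $\e^2j^{2/d}$ is small. In that case we use (5.1) and the inequalities $N(\lambda_{j,\e};\A_{D,\e})<j\le N(\lambda_{j,\e}+0;\A_{D,\e})$. Since $\nu(\mu)=\nu_0+O(\mu)$, they give
$$
\bigl|j-\nu_0|\OO|\lambda_{j,\e}^{d/2}\bigr|\le C(j^{1-1/d}+\e^2j^{1+2/d}).
$$
The same inequality holds for $\lambda_j^0$. Subtracting and applying the mean value theorem, we obtain (5.3). $\bullet$

\smallskip
By (5.2), the two counting functions agree up to $O(\lambda^{(d-1)/2})$ for $\lambda\le\e^{-4/3}$ and small $\e$. If $\nu'(0)\ne0$, this range is exact: for $\e^{-4/3}\ll\lambda\ll\e^{-2}$ their difference is asymptotic to $\nu'(0)|\OO|\e^2\lambda^{d/2+1}$.

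\hd{5.2. Proof of Theorem 5.1.}
A linear change of variables preserves the class of operators and the set $\mathcal T$. By Lemma 4.4, it changes the right-hand side of (5.1) by a bounded factor. So we may assume that $\Gamma=\Z^d$.

For an integer $l\ge1$, the operator $\A_{1/l}$ is $\Z^d$-periodic and has the same problem data as $\A$. Put
$$
r=l\e,\qquad\DD=r^{-1}\OO,\qquad\mu=r^2\lambda .
$$
By scaling, $N(\lambda;\A_{D,\e})=N(\mu;(\A_{1/l})_\DD)$. The integrated density of states of $\A_{1/l}$ at $\mu$, multiplied by $|\DD|$, equals $|\OO|\e^{-d}\NN(\e^2\lambda)$. Also $|B_1(\DD)|=r^{-d}|B_r(\OO)|$. In view of Proposition 4.6 and Lemma 4.4, it remains to choose $l$ so that $\mu$ stays in a compact subset of $(0,\infty)$ and the symbol of $\A_{1/l}$ at the energy $\mu$ stays in a compact set of regular symbols.

\textit{Part} $2^\circ$. The first claim is Proposition 4.3. Take $l=1$. The symbols $a(\cdot,\mu)$, $\mu\in\mathcal K$, form a compact set, and they are regular by Lemma 4.2.

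\textit{Part} $1^\circ$. Take $\mu_*=c_0$. We first check that every $\mu\in[c_0/4,c_0]$ is noncritical for $\A^0$, viewed as a $\Z^d$-periodic operator. The space $\Ker(\A^0(k)-\mu)$ is spanned by the functions $e^{i\langle\xi-k,x\rangle}z$, where $\xi\in k+2\pi\Z^d$ and $S(\xi)z=\mu z$. Since $S(\xi)\ge c_0|\xi|^2$, we must have $|\xi|\le1$, so at most one $\xi$ occurs. For $e=\xi$, homogeneity gives $\langle\partial_eS(\xi)z,z\rangle=2\mu|z|^2>0$, as required.

Let $\fK^0$ be the set of the symbols (4.3) of all operators $b(\D)^*g^0b(\D)$ with constant coefficients obeying the bounds of Subsections 1.1 and 1.2, taken at the energies $\mu\in[c_0/4,c_0]$. This set is a continuous image of a compact set of parameters. Hence it is compact, and it consists of regular symbols by Lemma 4.2. Since regularity is an open condition in $C^1$, some closed $C^1$-neighborhood of $\fK^0$ consists of regular symbols. The symbols in this neighborhood which satisfy (4.2) form a compact set $\fK$. It depends only on the problem data.

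Let $\B_l$, $\B^0$ and $a_l$, $a^0$ be the operators and symbols of Subsection 4.1 for $\A_{1/l}$ and $\A^0$. With $Q=M\Pi-(\mu+1)I$ we have
$$
\B_l^{-1}-(\B^0)^{-1}=(I-\B_l^{-1}Q)\bigl((\A_{1/l}+I)^{-1}-(\A^0+I)^{-1}\bigr)(I-Q(\B^0)^{-1}).
$$
By Theorem 1.1, $\sup_k|a_l(k)-a^0(k)|\le C/l$. Together with (4.2), this gives
$$
|\widehat a_l(y)-\widehat a^0(y)|\le Cl^{-1/2}e^{-c|y|/2}.
$$
Hence there is $l_0$, depending only on the problem data, such that $a_l\in\fK$ for $l\ge l_0$ and $\mu\in[c_0/4,c_0]$.

Put $\delta=c_0l_0^{-2}$. If $\e^2\lambda\le\delta$, let $l$ be the integer part of $(c_0/(\e^2\lambda))^{1/2}$. Then $l\ge l_0$ and $\mu=l^2\e^2\lambda\in[c_0/4,c_0]$. $\bullet$

\hd{5.3. The Neumann problem.}
Let $\OO$ be a bounded Lipschitz domain. Assume that
$$
\|\nabla u\|_{L_2(\OO)}\le C\bigl(\|b(\D)u\|_{L_2(\OO)}+\|u\|_{L_2(\OO)}\bigr),\qquad u\in H^1(\OO;\C^n).
\eqno(5.4)
$$
This is trivial for $b(\D)=\D$, and it is Korn's inequality in the case of elasticity. Let $\A_{N,\e}$ be the operator given on $H^1(\OO;\C^n)$ by the integral $\fa_\e$ taken over $\OO$.

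\hd{Theorem 5.4.} \textit{Let $\lambda\ge1$, and let $\e^2\lambda$ be as in part $1^\circ$ or $2^\circ$ of Theorem 5.1. Then}
$$
\bigl|N(\lambda;\A_{N,\e})-|\OO|\,\e^{-d}\NN(\e^2\lambda)\bigr|\le C\lambda^{(d-1)/2},
$$
\textit{where $C$ now depends also on $\OO$ and the constant in} (5.4).

\hd{Proof.}
We rescale as in Subsection 5.2. Since $\lambda\ge1$, the factor $r\asymp\lambda^{-1/2}$ is bounded above. Therefore (5.4) holds in $\DD=r^{-1}\OO$ with a uniform constant. Moreover, Stein's extension operator for $\OO$, which is bounded both in $L_2$ and in $H^1$ [St, Chapter VI], rescales to uniformly bounded extension operators $H^1(\DD)\to H^1(\R^d)$.

Steps 1 and 2 of the proof of Lemma 4.5 apply to the form domain $H^1(\DD;\C^n)$ without change. Step 3 uses the boundary condition only through (4.7), and the two facts just mentioned provide an extension satisfying (4.7). So Lemma 4.5 and Proposition 4.6 hold for the Neumann realization. We conclude as in Subsection 5.2, using $|B_r(\OO)|\le Cr$. $\bullet$

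\begin{thebibliography}{BeLP}

\bibitem[AC]{AC} Allaire G., Conca C., \textit{Bloch wave homogenization and spectral asymptotic analysis}, J. Math. Pures Appl. \textbf{77} (1998), 153--208.

\bibitem[BaPa]{BaPa} Bakhvalov N.~S., Panasenko G.~P., \textit{Homogenization: averaging processes in periodic media}, Kluwer, Dordrecht, 1989.

\bibitem[BeLP]{BeLP} Bensoussan A., Lions J.-L., Papanicolaou G., \textit{Asymptotic analysis for periodic structures}, North-Holland, Amsterdam, 1978.

\bibitem[BSo]{BSo} Birman M.~Sh., Solomyak M.~Z., \textit{Remarks on the spectral shift function}, Zap. Nauchn. Sem. LOMI \textbf{27} (1972), 33--46.

\bibitem[BSu]{BSu} Birman M.~Sh., Suslina T.~A., \textit{Second order periodic differential operators. Threshold properties and homogenization}, St.~Petersburg Math. J. \textbf{15} (2004), 639--714.

\bibitem[CDG]{CDG} Cherkaev E., Davies B., Guenneau S., Thalhammer C., Wellander N., \textit{High-frequency spectral asymptotics and homogenization for quasiperiodic operators}, arXiv:2607.03064.

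\bibitem[CT]{CT} Combes J.~M., Thomas L., \textit{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. \textbf{34} (1973), 251--270.

\bibitem[C]{C} Courant R., \textit{\"Uber die Eigenwerte bei den Differentialgleichungen der mathematischen Physik}, Math. Z. \textbf{7} (1920), 1--57.

\bibitem[DM]{DM} van den Dries L., Miller C., \textit{Geometric categories and o-minimal structures}, Duke Math. J. \textbf{84} (1996), 497--540.

\bibitem[FL]{FL} Frank R.~L., Larson S., \textit{Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains}, Invent. Math. (2025).

\bibitem[GN]{GN} G\'erard C., Nier F., \textit{The Mourre theory for analytically fibered operators}, J. Funct. Anal. \textbf{152} (1998), 202--219.

\bibitem[HSj]{HSj} Helffer B., Sj\"ostrand J., \textit{\'Equation de Schr\"odinger avec champ magn\'etique et \'equation de Harper}, Lecture Notes in Phys., vol. 345, Springer, Berlin, 1989, pp. 118--197.

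\bibitem[I1]{I1} Ivrii V., \textit{Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary}, Funct. Anal. Appl. \textbf{14} (1980), 98--106.

\bibitem[I2]{I2} Ivrii V., \textit{Microlocal analysis and precise spectral asymptotics}, Springer, Berlin, 1998.

\bibitem[I3]{I3} Ivrii V., \textit{Sharp spectral asymptotics for operators with irregular coefficients. II. Domains with boundaries and degenerations}, Comm. Partial Differential Equations \textbf{28} (2003), 103--128.

\bibitem[KLS]{KLS} Kenig C.~E., Lin F., Shen Z., \textit{Estimates of eigenvalues and eigenfunctions in periodic homogenization}, J. Eur. Math. Soc. \textbf{15} (2013), 1901--1925.

\bibitem[L]{L} Lapidus M.~L., \textit{Fractal drum, inverse spectral problems for elliptic operators and a partial resolution of the Weyl--Berry conjecture}, Trans. Amer. Math. Soc. \textbf{325} (1991), 465--529.

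\bibitem[NS]{NS} Netrusov Yu., Safarov Yu., \textit{Weyl asymptotic formula for the Laplacian on domains with rough boundaries}, Comm. Math. Phys. \textbf{253} (2005), 481--509.

\bibitem[PSu]{PSu} Pakhnin M.~A., Suslina T.~A., \textit{Operator error estimates for homogenization of the elliptic Dirichlet problem in a bounded domain}, Algebra i Analiz \textbf{24} (2012), no. 6, 139--177.

\bibitem[Ph]{Ph} Pham The Lai, \textit{Meilleures estimations asymptotiques des restes de la fonction spectrale et des valeurs propres relatifs au laplacien}, Math. Scand. \textbf{48} (1981), 5--38.

\bibitem[Pr]{Pr} Prange C., \textit{First-order expansion for the Dirichlet eigenvalues of an elliptic system with oscillating coefficients}, arXiv:1111.2517.

\bibitem[Se]{Se} Seeley R., \textit{An estimate near the boundary for the spectral function of the Laplace operator}, Amer. J. Math. \textbf{102} (1980), 869--902.

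\bibitem[Sh]{Sh} Shubin M.~A., \textit{The spectral theory and the index of elliptic operators with almost periodic coefficients}, Russian Math. Surveys \textbf{34} (1979), no. 2, 109--157.

\bibitem[St]{St} Stein E.~M., \textit{Singular integrals and differentiability properties of functions}, Princeton Univ. Press, Princeton, 1970.

\bibitem[Su]{Su} Suslina T.~A., \textit{Homogenization of the Dirichlet problem for elliptic systems: $L_2$-operator error estimates}, Mathematika \textbf{59} (2013), 463--476.

\bibitem[ZhKO]{ZhKO} Zhikov V.~V., Kozlov S.~M., Oleinik O.~A., \textit{Homogenization of differential operators and integral functionals}, Springer, Berlin, 1994.

\bibitem[Z]{Z} Zhuge J., \textit{First-order expansions for eigenvalues and eigenfunctions in periodic homogenization}, arXiv:1804.10739.

\end{thebibliography}
\end{document}
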